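\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,fullpage}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coroll}[lemma]{Corollary}
\newtheorem{defin}[lemma]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\Hm}{\mathcal{H}^{n-2}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{Regularity and cracks in three-dimensional epitaxially strained films}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study minimizers of the energy of an epitaxially strained film in linear elasticity. In three dimensions, we prove that away from a closed subset of the substrate of finite length, the film has no cracks and is bounded by a $C^{1,\alpha}$ surface, vertical walls included. The analogous statement holds in all dimensions $n\le 7$, with an exceptional set of finite $(n-2)$-dimensional measure. We also show that weak minimizers are strong ones. Finally, we construct a cracked film, which shows that the dimension bound is optimal in the class of minimizers considered.
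\end{abstract}

\section{Introduction}

A crystalline film grown on a substrate with a different lattice spacing can lower its strain energy by giving up its flat shape. Depending on the misfit and on the amount of material, it forms ripples, islands, or sharp grooves which penetrate the film like cracks (see \cite{GN,SM}). A basic question about the variational models of this phenomenon is how singular an optimal shape can be.

In the standard model, the film occupies the region $\Om_h^+:=\{(x',x_n)\in\omega\times\R:\ 0<x_n<h(x')\}$ above an open set $\omega\subset\R^{n-1}$, and has the energy
\begin{equation}\label{eq:energy}
\int_{\Om_h^+}W(e(u)+E_0)\ud x+\int_\omega\sqrt{1+|\nabla h|^2}\ud x'.
\end{equation}
The displacement $u$ takes values in $\R^n$ and vanishes on the rigid substrate. Further, $e(u)$ is its symmetric gradient, $E_0$ is the mismatch strain, and $W(E)=\C E:E$ is a positive definite quadratic form on symmetric matrices. The volume of the film is prescribed. Along a minimizing sequence, the profile may develop vertical walls, and thin grooves may collapse to vertical cracks. The latter are called cuts, and their area is counted twice in the relaxed energy.

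For $n=2$, existence of minimizers goes back to Bonnetier and Chambolle \cite{BC}. Fonseca, Fusco, Leoni and Morini \cite{FFLM} proved for isotropic materials that a minimizer has finitely many cusps and cuts, and that its profile is a regular curve away from them (see also \cite{FM}). Bella, Goldman and Zwicknagl \cite{BGZ} adapted this theory to islands on an unbounded substrate in the small slope approximation, and found the scaling law of the energy for $n=2,3$. These regularity results rest on an interior ball condition in the spirit of \cite{CL}, which is a planar phenomenon.

For $n\ge3$, weak minimizers were constructed by Chambolle and Solci \cite{CS} for energies which control the full gradient, and by Crismale and Friedrich \cite{CF} in linear elasticity. The stability of smooth critical configurations is studied in \cite{Bon}. For a model without the graph constraint, Kholmatov and Piovano \cite{KP} showed that the free surface is essentially closed. To our knowledge, the planar structure theorem has had no counterpart in the physical dimension $n=3$.

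We prove such a counterpart for $2\le n\le7$ and arbitrary $\C$ (see Theorem \ref{th:main}). For every minimizer there is a relatively closed set $S\subset\omega$ such that above $\omega\setminus S$ there are no cuts and the free surface, including its vertical part, is a $C^{1,\alpha}$ hypersurface. If $E_0$ is constant and $\omega$ is a bounded Lipschitz set, then
\begin{equation}\label{eq:intro}
\Hm(S)\le C\left(\Hm(\partial\omega)+W(E_0)|\omega|\right),
\end{equation}
where $C$ depends only on $n$ and $\C$. For $n=3$, all singularities thus lie above a set of finite length, and the bound does not depend on the thickness of the film. For $n=2$, the set $S$ is finite, as in \cite{FFLM}. We also show that the whole free surface is essentially closed, so that weak minimizers are strong ones in the sense of \cite{DCL}. The results are local. They hold for all $\Lambda$-minimizers (see Definition \ref{def:min}), in particular for periodic films and for islands on an unbounded substrate. In this class the dimension $n-2$ cannot be lowered, since cuts do occur (see Theorem \ref{th:crack}).

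The main difficulty comes from the graph constraint. Material can be added at a point only if everything below it is filled as well. Near a vertical wall or a cut, there may be no admissible perturbation of the shape in a small ball at all. We therefore work in columns of small radius $r$. By removing material we find a finite measure $m$ on $\omega$, which controls the deviation from perimeter minimality in every ball of a column at once. The set $S$ consists of points where $m$ has large $(n-2)$-density. We then repair a whole column in a single step. The elastic cost is that of about $1/r$ balls, which is just too much. A comparison of the film with its own vertical translates reduces it to the cost of $r^{-1/2}$ balls (see Proposition \ref{prop:column}). This suffices to run an iteration of the kind used for optimal design problems in \cite{Lin,FJ}.

The construction requires a Korn--Poincar\'e inequality without the exceptional set of \cite{CCS}, since such a set cannot be cut out of a subgraph. We derive it from the one-sided minimality of the film. For related planar results in fracture mechanics we refer to \cite{Fri,LLL}.

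Let us also say what is not proven. We do not describe the singularities above $S$, and we obtain the zero contact angle condition only away from $S$. The example with a cut uses an anisotropic $\C$, a non-constant $E_0$ and clamped lateral sides. The restriction $n\le7$ enters only through the regularity theory of minimal surfaces.

The paper is organized as follows. Section \ref{sec:notation} contains the notation and the results that we quote. In Section \ref{sec:first} we introduce the relaxed energy and the measure $m$. The regularity theorem is stated and proven in Section \ref{sec:reg}, and the example is given in Section \ref{sec:crack}.

\section{Notation and preliminary results}\label{sec:notation}

Unless stated otherwise, $C$ denotes a constant which depends only on $n$ and $\C$, and $a\les b$ means $a\le Cb$. Open balls in $\R^n$ and $\R^{n-1}$ are written $B_r(x)$ and $B'_r(x')$. For a set $A$ of locally finite perimeter, $P(A;U)$ is its perimeter in $U$, $\partial^*A$ its reduced boundary, $\nu$ its outer normal, and $A^t$ the set of its points of density $t$ (see \cite{AFP,Mag}). A rigid motion is an affine map $a$ with $e(a)=0$. If $a$ is affine, $B$ is a ball and $T\subset B$ satisfies $|T|\ge\delta|B|$, then
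\begin{equation}\label{eq:affine}
\sup_B|a|\le C(n,\delta)\sup_T|a|.
\end{equation}

We refer to \cite{DM} for the space $GSBD^2$ of generalized special functions of bounded deformation $v$ with $e(v)\in L^2$ and jump set $J_v$ of finite measure. For every unit vector $\tau$, on almost every line parallel to $\tau$, the function $v\cdot\tau$ is in $SBV_{\rm loc}$, has derivative $e(v)\tau\cdot\tau$, and jumps only on $J_v$. The space is stable under multiplication by characteristic functions of sets of finite perimeter. If $v\in L^2$, it may also be multiplied by a smooth cut-off $\zeta$, and $e(\zeta v)=\zeta e(v)+v\odot\nabla\zeta$. If $J_v$ is $\Hn$-negligible in a bounded Lipschitz domain, then $v\in H^1$ there (see \cite{CCS}). We use the following compactness result \cite[Theorem 1.1]{CC}; for the form \eqref{eq:diverge} see Section 2 of that paper.

\begin{theorem}\label{th:CC}
Let $B$ be a ball, and let $v_j\in GSBD^2(B)$ with $\|e(v_j)\|_{L^2}+\Hn(J_{v_j})$ bounded. Along a subsequence, there are a Caccioppoli partition $(P_i)$ of $B$, rigid motions $a^i_j$ and $v\in GSBD^2(B)$ such that $v_j-a_j^i\to v$ a.e.\ in $P_i$, $e(v_j)\rightharpoonup e(v)$ in $L^2$, and $\Hn(J_v)\le\liminf\Hn(J_{v_j})$. Moreover, for almost every unit vector $\tau$,
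\begin{equation}\label{eq:diverge}
|(a^i_j-a^k_j)\cdot\tau|\to\infty\quad\text{a.e.\ in $B$, for all }i\ne k.
\end{equation}
\end{theorem}

If $(v_j)$ is bounded in $L^1$, then the $a^i_j$ are bounded, so that the partition is trivial and we may take $a^i_j=0$.

Next we recall Miranda's vertical rearrangement (see \cite[Lemma 14.7]{Giu}). From now on, $\Om_h:=\{x_n<h(x')\}$ includes the substrate.

\begin{lemma}\label{lem:miranda}
Let $h$ be a bounded $BV$ function on a ball $D\subset\R^{n-1}$, and let $F\triangle\Om_h\Subset D\times\R$. Then $\tilde h:=h+\int_\R(\chi_F-\chi_{\Om_h})\ud x_n$ satisfies $P(\Om_{\tilde h};D\times\R)\le P(F;D\times\R)$.
\end{lemma}

For a ball $B$ set $\psi(A;B):=P(A;B)-\inf\{P(F;B):\ F\triangle A\Subset B\}$. The first part of the next theorem combines the usual compactness argument for perimeter minimizers with Simons' theorem (see \cite[Chapters 21 and 28]{Mag}). The second part is due to Tamanini \cite{Tam}.

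\begin{theorem}\label{th:minsurf}
Let $2\le n\le 7$.
\begin{itemize}
\item[(i)] If $\psi(A_j;B_R)\to0$ for every $R$, then a subsequence converges in $L^1_{\rm loc}$ to a set $H$ which is an open half-space, $\R^n$, or empty, and $\Hn\res\partial^*A_j\rightharpoonup\Hn\res\partial H$.
\item[(ii)] Let $0<\alpha<1/2$. If $r^{1-n-2\alpha}\psi(A;B_r(y))$ is bounded for all $y$ near $x$ and all small $r$, then near $x$ the set $A$ is equivalent to the empty set, to $\R^n$, or to one side of a $C^{1,\alpha}$ hypersurface.
\end{itemize}
\end{theorem}

We close with the standard density estimate.

\begin{lemma}\label{lem:density}
Let $y\in A^1$ and $\Lambda r\le1$. If $P(A\cap B_\rho(y))\le2\Hn(A\cap\partial B_\rho(y))+\Lambda|A\cap B_\rho(y)|$ for a.e.\ $\rho<r$, then $|A\cap B_r(y)|\ge4^{-n}|B_r|$.
\end{lemma}
\begin{proof}
For $f(\rho):=|A\cap B_\rho(y)|>0$ we have $\Lambda f\le|B_1|^{1/n}f^{1-1/n}$. The isoperimetric inequality therefore gives $(n-1)|B_1|^{1/n}f^{1-1/n}\le2f'$, and we integrate.
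\end{proof}

\section{First properties of minimizers}\label{sec:first}

\subsection{The relaxed energy}

Let $\omega\subset\R^{n-1}$ be open, and let $E_0$ be a bounded measurable field of symmetric matrices on $\omega\times\R$. The shape of the film is described by a profile $h\in BV_{\rm loc}(\omega)$, $h\ge0$, and by the height $g$ of the tips of the cuts. Here $g:\omega\to[0,\infty]$ is a Borel function such that $\{g<\infty\}$ is countably $\Hm$-rectifiable. We write
\[
\Om:=\Om_h,\qquad K:=\{x\in\Om^1:\ x_n>g(x')\},\qquad\Gamma:=\partial^*\Om\cup K,\qquad\mu:=\Hn\res\partial^*\Om+2\Hn\res K,
\]
all sets being taken in $\omega\times\R$. Note that $\Om^1-te_n\subset\Om^1$ for $t\ge0$, and that $\Hn=\Hm\otimes\ud x_n$ on $\{g<\infty\}\times\R$.

A \emph{configuration} is a triple $(u,h,g)$, where $u\in GSBD^2_{\rm loc}(\omega\times\R)$ vanishes outside $\Om_h^+$ and $\Hn(J_u\setminus\Gamma)=0$. Its energy above $D\subset\omega$ is
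\[
\F(u,h,g;D):=\int_{\Om_h^+\cap(D\times\R)}W(e(u)+E_0)\ud x+\mu(D\times\R).
\]
For given $u$ and $h$, the best choice of $g$ amounts to prolonging the jump set upwards, negligible sets being disregarded. Thus $\F$ is the relaxation of \eqref{eq:energy} found in \cite{BC,CS,CF}. Objects associated with a competitor carry a tilde.

\begin{defin}\label{def:min}
Let $\Lambda\ge0$. A configuration is a $\Lambda$-minimizer if for every open $D\Subset\omega$ its energy above $D$ is finite and
\[
\F(u,h,g;D)\le\F(\tilde u,\tilde h,\tilde g;D)+\Lambda\int_D|h-\tilde h|\ud x'
\]
for all configurations which differ from it only above a compact subset of $D$.
\end{defin}

Material can always be removed. Indeed, if $0\le\tilde h\le h$, then $(u\chi_{\tilde\Om},\tilde h,g)$ is a configuration with cuts $K\cap\tilde\Om^1$, and the elastic energy does not increase. In particular, truncating $h$ at a constant height never increases $\F$. As in \cite{FFLM,BGZ}, the volume constraint can be replaced by a penalization.

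\begin{prop}\label{prop:penal}
Let $E_0$ be constant and $V>0$.
\begin{itemize}
\item[(i)] Let $\omega$ be bounded, $\bar h\in(0,\infty]$ and $V<\bar h|\omega|$. A minimizer of $\F(\cdot\,;\omega)$ subject to $\int_\omega h=V$ and $h\le\bar h$ is a $\Lambda$-minimizer with $\Lambda=W(E_0)/(1-V/(\bar h|\omega|))$. The same holds for periodic configurations, with $\omega$ any periodicity cell.
\item[(ii)] Let $\omega=\R^{n-1}$. A minimizer of $\lim_{R\to\infty}(\F(\cdot\,;B_R')-|B_R'|)$ subject to $\int h=V$ is a $\Lambda$-minimizer with $\Lambda=F(V)/V$, where $F(V)$ is the minimal energy.
\end{itemize}
\end{prop}

For $\bar h<\infty$ and uniformly star-shaped Lipschitz sets $\omega$, minimizers in (i) exist by \cite{CF}. The setting in (ii) is that of \cite{BGZ}, with the exact surface energy and linear elasticity.

\begin{proof}
In (i) we first truncate the competitor at height $\bar h$, which does not increase $|h-\tilde h|$. Let $\tilde V$ be its volume. If $\tilde V\ge V$, a further truncation restores the volume at no cost. If $\tilde V<V$, it suffices to restore it at a cost of at most $\Lambda(V-\tilde V)$. To this end we translate the competitor by $te_n$, $0\le t\le\bar h$, and truncate at height $\bar h$. The energy grows by at most $W(E_0)|\omega|t$. The volume grows continuously, by $\int\min\{t,\bar h-\tilde h\}\ge t(|\omega|-V/\bar h)$. This proves (i).

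In (ii), the case $\tilde V\ge V$ is the same. If $0<\tilde V<V$, a dilation by the factor $(V/\tilde V)^{1/n}$ multiplies the energy by at most $V/\tilde V$. Hence the competitor has energy at least $F(V)\tilde V/V=F(V)-\Lambda(V-\tilde V)$, which is also true if $\tilde V=0$.
\end{proof}

\subsection{Removing material}

Let $(u,h,g)$ be a $\Lambda$-minimizer. If $\tilde h\le h$ is a $BV_{\rm loc}$ function which agrees with $h$ outside a compact subset of $D\Subset\omega$, then
\begin{equation}\label{eq:remove}
\mu(D\times\R)\le P(\tilde\Om;D\times\R)+2\Hn(K\cap\tilde\Om^1\cap(D\times\R))+\Lambda\int_D(h-\tilde h)\ud x'.
\end{equation}
We need not assume $\tilde h\ge0$, since passing to the positive part does not increase the right-hand side. The next lemma takes the place of the interior ball condition. As for minimal graphs, the normal, extended vertically, acts as a calibration.

\begin{lemma}\label{lem:calib}
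There is a measurable field $\xi=\xi(x')\in\R^n$ with $|\xi|\le1$ such that for every Lipschitz function $\varphi\ge0$ with compact support in $\omega\times\R$,
\begin{equation}\label{eq:calib}
\int\varphi\ud\mu\le\int_\Om(\xi\cdot\nabla\varphi+\Lambda\varphi)\ud x\le\int_\Om(|\nabla\varphi|+\Lambda\varphi)\ud x.
\end{equation}
Moreover, $m:=\Lambda-\dv\xi$ is a nonnegative measure on $\omega$, and for every bounded Lipschitz open set $D\subset\omega$,
\begin{equation}\label{eq:mass}
m(D)\le\Hm(\partial D)+\Lambda|D|.
\end{equation}
\end{lemma}
\begin{proof}
The measure $\nu_n\Hn\res\partial^*\Om=-\partial_n\chi_\Om$ is the image of the Lebesgue measure under $x'\mapsto(x',h(x'))$. Hence $\xi(x'):=\nu(x',h(x'))$ is defined almost everywhere.

We may assume that $\varphi$ is smooth. Set $\phi(x):=\int_{-\infty}^{x_n}\varphi(x',s)\ud s$. For small $t>0$, the map $T_t(x):=x-t\phi(x)e_n$ is a diffeomorphism, and it maps $\Om$ onto the subgraph of $\tilde h:=h-t\phi(\cdot,h)$. Since $T_t$ moves points downwards, $K\cap T_t(\Om^1)\subset T_t(K)$. We insert this in \eqref{eq:remove} and differentiate the area formula at $t=0$. With $\nu$ denoting also the normal to $K$, we get
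\[
\int(\partial_n\phi-\nu_n\,\nu\cdot\nabla\phi)\ud\mu\le\Lambda\int_\Om\varphi\ud x.
\]
Now $\partial_n\phi=\varphi$, and $\nu_n=0$ a.e.\ on $K$. Thus \eqref{eq:calib} follows from
\[
\int_{\partial^*\Om}\nu_n\,\nu\cdot\nabla\phi\ud\Hn=\int_\omega\xi(x')\cdot\nabla\phi(x',h(x'))\ud x'=\int_\Om\xi\cdot\nabla\varphi\ud x.
\]
Choosing $\varphi=\zeta(x')\eta(x_n)$ with $\eta$ supported in $(-\infty,0)$, we find $\int(\xi\cdot\nabla\zeta+\Lambda\zeta)\ud x'\ge0$ for $\zeta\ge0$, that is, $m\ge0$. Letting $\zeta\uparrow\chi_D$ with $\int|\nabla\zeta|\to\Hm(\partial D)$ gives \eqref{eq:mass}.
\end{proof}

Let $B_r(y)\Subset\omega\times\R$ and $\Lambda r\le1$. Radial test functions in \eqref{eq:calib} show that $\mu(B_\rho(y))\le\Hn(\Om\cap\partial B_\rho(y))+\Lambda|\Om\cap B_\rho(y)|$ for a.e.\ $\rho<r$. With Lemma \ref{lem:density} we obtain
\begin{equation}\label{eq:dens}
\mu(B_r(y))\les r^{n-1},\qquad\text{and}\qquad|\Om\cap B_r(y)|\ge4^{-n}|B_r|\quad\text{if }y\in\Om^1.
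\end{equation}
The second estimate gives $(y_n-r)r^{n-1}\les\int_{B'_r(y')}h$ for $y\in\Om^1$, so that $h$ is locally bounded. We may therefore combine \eqref{eq:remove} with Lemma \ref{lem:miranda}, and find for all balls $B\Subset\omega\times\R$
\begin{equation}\label{eq:inner}
P(\Om;B)\le P(F;B)+\Lambda|B|\qquad\text{if }F\subset\Om\text{ and }\Om\setminus F\Subset B.
\end{equation}

We measure the distance of the film from a perimeter minimizer without cuts by
\[
\Psi(x,r):=\psi(\Om;B_r(x))+2\Hn(K\cap B_r(x)).
\]
This quantity is monotone with respect to inclusion of balls. The following bound does not depend on $x_n$.

\begin{prop}\label{prop:dev}
If $B_r(x)\Subset\omega\times\R$, then $\Psi(x,r)\le2r\,m(B'_r(x'))+\Lambda|B_r|$.
\end{prop}
\begin{proof}
Let $F\triangle\Om\Subset B:=B_r(x)$, and let $\varphi\in C_c^\infty(B;[0,1])$ be equal to one near $\overline{F\triangle\Om}$. We mollify $\xi$, integrate by parts and use $-\dv\xi\le m\otimes\ud x_n$ to get
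\[
\int_\Om\xi\cdot\nabla\varphi\ud x=\int_F\xi\cdot\nabla\varphi\ud x\le P(F;B)+2r\,m(B'_r(x')).
\]
It remains to insert this in \eqref{eq:calib} and to let $\varphi\uparrow\chi_B$.
\end{proof}

\section{Regularity of minimizers}\label{sec:reg}

In this section $2\le n\le7$ and $\alpha:=3/16$. We call a point of $\omega\times\R$ \emph{regular} if it has a neighborhood in which $K$ is $\Hn$-negligible and $\Om$ is equivalent to the empty set, to $\R^n$, or to one side of a $C^{1,\alpha}$ hypersurface. Our main result is the following.

\begin{theorem}\label{th:main}
Let $(u,h,g)$ be a $\Lambda$-minimizer.
\begin{itemize}
\item[(i)] There is a relatively closed set $S\subset\omega$ such that every point of $(\omega\setminus S)\times\R$ is regular, and such that for every bounded Lipschitz open set $D\subset\omega$,
\[
\Hm(S\cap D)\le C(n,\C)\left(\Hm(\partial D)+\Lambda|D|\right).
\]
\item[(ii)] The profile $h$ has a lower semicontinuous representative whose open subgraph $O$ satisfies $u\in H^1_{\rm loc}(O)$ and $\Hn(\Gamma\triangle\partial O)=0$, the boundary being taken in $\omega\times\R$.
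\end{itemize}
\end{theorem}

We split the proof into several steps. We first show that in balls where $\Psi$ is small, a Korn--Poincar\'e inequality holds and the elastic energy does not concentrate. We then bound $\Psi$ in terms of the elastic energy, and finally iterate the two estimates. We set
\[
M(x,r):=\fint_{B_r(x)}|e(u)|^2\ud y,
\]
and call a ball $B_r(x)$ \emph{$\eps$-flat} if
\[
B_{r/\eps}(x)\Subset\omega\times\R,\qquad\Lambda r\le\eps,\qquad\Psi(x,r/\eps)\le\eps r^{n-1}.
\]
Consider a sequence of minimizers and of $\eps_j$-flat balls with $\eps_j\to0$, and rescale these balls to $B_1$. By Theorem \ref{th:minsurf}(i), along a subsequence,
\begin{equation}\label{eq:flatlimit}
\Om_j\to H\ \text{ in }L^1_{\rm loc}(\R^n)\qquad\text{and}\qquad\mu_j\rightharpoonup\Hn\res\partial H,
\end{equation}
where $H$ is an open half-space, $\R^n$, or empty.

\subsection{A Korn--Poincar\'e inequality}

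The first lemma shows that small pieces of the film cannot move independently of their surroundings. It relies on the fact that cuts are counted twice. We consider a sequence of minimizers which have been translated and dilated, and whose displacements have been multiplied by constants. We assume that they are defined on a fixed ball $B$, that \eqref{eq:calib} holds there with $\Lambda=1$, and that $e(u_j)$ is bounded in $L^2(B)$. Then $\mu_j(B)$ is bounded. Along a subsequence, $\Om_j\to\Om_\infty$ a.e., $\mu_j\rightharpoonup\mu_\infty$, and Theorem \ref{th:CC} applies to $(u_j)$.

\begin{lemma}\label{lem:pieces}
In this situation, every element $P_i$ of the partition has the following properties.
\begin{itemize}
\item[(i)] $\mu_\infty\ge\Hn\res\partial^*\Om_\infty+2\Hn\res(\partial^*P_i\cap\Om_\infty^1)$ in $B$.
\item[(ii)] If $y\in(P_i\cap\Om_\infty)^1$ and $B_1(y)\subset B$, then $|P_i\cap\Om_\infty|\ge4^{-n}|B_1|$.
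\end{itemize}
\end{lemma}
\begin{proof}
(i) The two measures on the right are mutually singular, and the bound by the first one is the lower semicontinuity of the perimeter. For the second one we use slicing, as in \cite{BCS}. Up to a negligible set, $\partial^*P_i\cap\Om_\infty^1$ is equal to $I:=\partial^*(\Om_\infty\cap P_i)\cap\partial^*(\Om_\infty\setminus P_i)$. Fix an open set $U\Subset B$, $\eta>0$, and $\tau$ as in \eqref{eq:diverge}. For a line $\ell$ parallel to $\tau$ let
\[
N_j(\ell):=\#(\ell\cap U\cap\partial^*\Om_j)+2\#(\ell\cap U\cap K_j)+\eta\int_{\ell\cap U}|e(u_j)|^2\ud\mathcal H^1.
\]
We claim that $\liminf N_j(\ell)\ge2\#(\ell\cap U\cap I)$ for almost every $\ell$. We may pass to a subsequence along which the lower limit is a finite limit.

Each point of $\ell\cap U\cap I$ lies in an arbitrarily short segment $[p,p']\subset\ell$ with $p\in\Om_\infty\cap P_i$ and $p'\in\Om_\infty\cap P_k$, $k\ne i$, such that all the almost everywhere convergences hold at $p$ and $p'$. For a rigid motion $a$, the function $a\cdot\tau$ is constant on $\ell$. Hence \eqref{eq:diverge} gives $|(u_j(p)-u_j(p'))\cdot\tau|\to\infty$, while $e(u_j)$ is bounded in $L^2$ on the segment. For large $j$ the segment must therefore meet $K_j$ or $\partial^*\Om_j$. In the second case it does so at least twice, since $p,p'\in\Om_j$. This proves the claim.

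We integrate over $\ell$, use Fatou's lemma and let $\eta\to0$ to get $\mu_\infty(\overline U)\ge2\int_{U\cap I}|\nu\cdot\tau|\ud\Hn$. Since $U$ is arbitrary and $\tau$ ranges in a dense set, (i) follows.

(ii) Let $A:=P_i\cap\Om_\infty\cap B_\rho(y)$. For a.e.\ $\rho<1$ we have $P(A)=X+Y+Z$, where
\begin{gather*}
X:=\Hn(\partial^*A\cap\partial^*\Om_\infty),\qquad Y:=\Hn(\partial^*P_i\cap\Om_\infty^1\cap B_\rho(y)),\\
Z:=\Hn(P_i\cap\Om_\infty\cap\partial B_\rho(y)).
\end{gather*}
We approximate $A$ from outside (compare \cite{CT}). Let $\varrho_\eta$ be the standard radial mollifier, $w_\eta:=\chi_A*\varrho_\eta$, and $\varphi_\eta:=\min\{1,2w_\eta\}$. Then $\varphi_\eta\to1$ on $\partial^*A$, and (i) gives $\liminf\int\varphi_\eta\ud\mu_\infty\ge X+2Y$. On the other hand,
\[
\int_{\Om_\infty}|\nabla\varphi_\eta|\ud x\le2\int_{\partial^*A}\left(\int_{\Om_\infty\cap\{w_\eta<1/2\}}\varrho_\eta(z-x)\ud z\right)\ud\Hn(x).
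\]
At $x\in\partial^*A$, the set $\{w_\eta<1/2\}$, blown up by the factor $1/\eta$, converges to the outer half-space of $A$. The inner integral thus tends to $1/2$ if $x\in\Om_\infty^1$. It tends to $0$ if $x\in\partial^*\Om_\infty$, because $A\subset\Om_\infty$ and the two normals agree. Hence the right-hand side tends to $Y+Z$.

The inequality between the outer terms of \eqref{eq:calib} passes to the limit $j\to\infty$. Testing it with $\varphi_\eta$ yields $X+2Y\le Y+Z+|A|$, that is, $P(A)\le2Z+|A|$. We conclude by Lemma \ref{lem:density}.
\end{proof}

Set $c_0:=8^{-n}/2$. The next lemma allows us to pass from a ball to the doubled one.

\begin{lemma}\label{lem:step}
Let $B_{2r}(x)\Subset\omega\times\R$, $\Lambda r\le1$, $\lambda>0$ and $M(x,2r)\le\lambda^2$. For every $T\subset\Om\cap B_r(x)$ with $|T|\ge c_0|B_r|$ there is a rigid motion $a$ such that $T':=\{y\in\Om\cap B_{2r}(x):\ |u-a|\le Cr\lambda\}$ satisfies
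\[
|T'|\ge c_0|B_{2r}|\qquad\text{and}\qquad|T\cap T'|\ge|B_r|/C.
\]
\end{lemma}
\begin{proof}
We rescale to $x=0$ and $r=\lambda=1$. Suppose that the assertion fails with $C=j$ for some $u_j$ and $T_j$, and apply Lemma \ref{lem:pieces} in $B_2$. Each set $P_i\cap\Om_\infty$ which meets $B_1$ in positive measure has measure at least $2c_0|B_2|$, so there are finitely many of them. Since $|T_j\setminus\Om_\infty|\to0$, one of them satisfies $\inf_j|T_j\cap P_i\cap\Om_\infty|>0$ along a subsequence. The sets $T_j'$ defined with $a=a^i_j$ and $C=j$ contain $P_i\cap\Om_\infty$ up to sets of vanishing measure. This is a contradiction for large $j$.
\end{proof}

\begin{prop}\label{prop:korn}
Let $q:=2n/(n-1)$. There is $\eps_1=\eps_1(n)\le1/4$ with the following property. If $B_r(x)$ is $\eps_1$-flat, $\lambda>0$ and $M(x,4r)\le\lambda^2$, then there is a rigid motion $a$ such that
\begin{equation}\label{eq:korn}
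\left(r^{-n}\int_{\Om\cap B_{2r}(x)}|u-a|^q\ud y\right)^{1/q}\les r\lambda.
\end{equation}
If $x_n\le r$, one can take $a=0$.
\end{prop}
\begin{proof}
We rescale to $B_r(x)=B_1$ and $\lambda=1$. We first claim that for $\eps_1$ small and $C$ large there is a rigid motion $a$ with
\begin{equation}\label{eq:top}
|\{y\in\Om\cap B_4:\ |u-a|>C\}|\le c_0|B_1|/2.
\end{equation}
Otherwise there are counterexamples with $\eps_1=1/j$ and $C=j$. By \eqref{eq:flatlimit} and Lemma \ref{lem:pieces}(i), no $P_i$ has perimeter in the convex set $H\cap B_4$. This set is therefore contained in a single $P_i$, and $a=a^i_j$ satisfies \eqref{eq:top} for large $j$, a contradiction.

We now use a chain of balls, as is customary for Sobolev--Poincar\'e inequalities (see \cite{HK}). Let $y\in\Om^1\cap B_2$ be a point of approximate continuity of $u$. Set $B^k:=B_{2^{-k}}(y)$ and $\lambda_k(y):=(1+M(y,2^{-k}))^{1/2}$. For $l$ large, $a_l:=u(y)$ satisfies $|u-a_l|\le1$ on a set $T_l\subset\Om\cap B^l$ with $|T_l|\ge c_0|B^l|$. For $k=l-1,\dots,0$, Lemma \ref{lem:step} successively provides rigid motions $a_k$ and sets $T_k\subset\Om\cap B^k$ with
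\[
|T_k|\ge c_0|B^k|,\qquad|T_k\cap T_{k+1}|\ge|B^k|/C,\qquad|u-a_k|\les2^{-k}\lambda_k(y)\ \text{ on }T_k.
\]
We estimate $|a_k(y)-a_{k+1}(y)|$ by \eqref{eq:affine}, and $|a_0(y)-a(y)|$ by \eqref{eq:affine} and \eqref{eq:top}. Summation gives
\[
|u(y)-a(y)|\les\sum_{k\ge0}2^{-k}\lambda_k(y).
\]
On $B_2$ we have $\|\lambda_k\|_{L^2}\les1$ and $\|\lambda_k\|_{L^\infty}\les2^{kn/2}$. Hence $\|\lambda_k\|_{L^q}\les2^{k/2}$, and \eqref{eq:korn} follows.

If $x_n\le r$, then $B_2$ contains a ball of radius $1/2$ in the substrate, where $u=0$. In this case \eqref{eq:korn} implies $\sup_{B_2}|a|\les1$, and $a$ can be dropped.
\end{proof}

\subsection{Decay of the elastic energy}

\begin{lemma}\label{lem:decay}
There is $C_1=C_1(n,\C)\ge1$ such that for every $\theta\in(0,1/16)$ there is $\eps=\eps(n,\C,\theta)\le\eps_1$ with the following property. If $B_r(x)$ is $\eps$-flat, $\lambda>0$, $M(x,4r)\le\lambda^2$ and $\|E_0\|_\infty\le\eps\lambda$, then $M(x,4\theta r)\le C_1\lambda^2$.
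\end{lemma}
\begin{proof}
Consider a sequence of minimizers and balls satisfying the assumptions with $\eps=1/j$. With $a$ from Proposition \ref{prop:korn}, and $a=0$ if $x_n\le r$, set $v_j(y):=(r\lambda)^{-1}((u-a)\chi_\Om)(x+ry)$. It suffices to show that along a subsequence, $e(v_j)$ converges strongly in $L^2(B_{1/4})$ to a field which is bounded by $C(n,\C)$.

We may assume \eqref{eq:flatlimit}, and that the rescaled substrates converge to $\{y_n<s\}\subset H$ for some $s\in[-\infty,\infty]$. By Theorem \ref{th:CC} and \eqref{eq:korn} with $q>2$, we have $v_j\to v$ and $e(v_j)\rightharpoonup e(v)$ in $L^2(B_1)$, and $\|v\|_{L^2}\les1$. The same theorem, applied in balls away from $\partial H$, shows that $v\in H^1(H\cap B_1)$. Moreover, $v=0$ outside $G:=H\cap\{y_n>s\}$.

By minimality with respect to the displacement,
\begin{equation}\label{eq:EL}
\int\C(e(v_j)+E_j):e(w)\ud y=0
\end{equation}
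for all compactly supported $w\in GSBD^2(B_1)$ which vanish outside the film and jump only on $\Gamma_j$. Here $E_j$ is the rescaled mismatch, and $\|E_j\|_\infty\le1/j$. We take $w=\varphi\chi_{\Om_j}$ with $\varphi\in C_c^\infty(B_1\cap\{y_n>s\};\R^n)$. In the limit, $v$ is a weak solution of $\dv\C e(v)=0$ in $G\cap B_1$, traction free on $\partial H$ and equal to zero on $\{y_n=s\}$. Next we take $w=\zeta v_j$ with $\zeta\in C^\infty_c(B_1)$ in \eqref{eq:EL}, and test the limit equation with $\zeta v$. This gives
\[
\lim_{j\to\infty}\int\zeta W(e(v_j))\ud y=-\int\C e(v):(v\odot\nabla\zeta)\ud y=\int\zeta W(e(v))\ud y,
\]
so that $e(v_j)\to e(v)$ strongly in $L^2_{\rm loc}(B_1)$.

It remains to check that $\sup_{B_{1/4}}|e(v)|\les\|v\|_{L^2(B_1)}$. The set $G$ is empty, $\R^n$, a half-space, or a horizontal slab. The bound follows from the classical interior and boundary estimates for the system of elasticity, unless $G$ is a slab of thickness $t\le1$. In that case, the inequalities of Korn and Poincar\'e on cubes of side $t$ give $\int_G|w|^2\les t^2\int_G|e(w)|^2$ for all $w$ which vanish on the lower face. Testing the equation with $\zeta^2v$, we find
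\[
\int_G|\zeta v|^2\ud y\les t^2\int_GW(e(\zeta v))\ud y=t^2\int_GW(v\odot\nabla\zeta)\ud y.
\]
After $n+2$ iterations with nested cut-offs, $\int_{B_{1/2}}|v|^2\les t^{n+2}\int_{B_1}|v|^2$. The classical estimates in balls of radius $t/4$ now give the claim.
\end{proof}

\subsection{Adding material}

We come to the main estimate. It removes the graph constraint at the price of an error of relative size $r^{1/2}$.

\begin{prop}\label{prop:column}
Let $\lambda>0$ with $\|E_0\|_\infty\le\lambda$. Suppose that for every $t\ge0$ the ball $B_{4r}(x-te_n)$ is $\eps_1$-flat and $M(x-te_n,16r)\le\lambda^2$. Then, with $L:=\max\{x_n,r\}$,
\[
\Psi(x,r)\les(\lambda^2+\Lambda)\,r^{n-1}\sqrt{Lr}.
\]
\end{prop}
\begin{proof}
We write $\Theta:=(\lambda^2+\Lambda)r^{n-1}$, $B:=B_r(x)$, $Z:=B'_r(x')\times(-\infty,x_n+r)$ and $z_i:=x-ire_n$. We may assume that $|\Om\cap B|>0$. Then \eqref{eq:dens} and the fact that $\Om$ is a subgraph give
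\begin{equation}\label{eq:fat}
|\Om\cap B_{2r}(z_i)|\ge4^{-n}|B_r|\qquad\text{for all }i\ge0.
\end{equation}

\emph{Step 1: The competitor.} Let $l\ge1$ be an integer and $Q:=Z\cap\{y_n>x_n-lr\}$. Let $\tilde h\ge h$ be a profile with $\tilde\Om\setminus\Om\Subset Q$. We close within $Q$ all cuts whose tips lie in $Q$, by setting
\[
\tilde g:=\max\{g,x_n+r\}\ \text{ on }B_r'(x')\cap\{g>x_n-lr\},\qquad\tilde g:=g\ \text{ elsewhere}.
\]
We claim that
\begin{equation}\label{eq:heal}
P(\Om;Z)-P(\tilde\Om;Z)+2\Hn(K\cap Z)-2\Hn(\tilde K\cap Z)\les\Theta\,lr.
\end{equation}

For $0\le i\le l$ let $a_i$ be the rigid motion given by Proposition \ref{prop:korn} for $B_{4r}(z_i)$, with $a_i=0$ if this ball meets the substrate. By \eqref{eq:korn}, \eqref{eq:fat} and \eqref{eq:affine}, we have $|a_i-a_{i+1}|\les r\lambda$ on $B_{20r}(z_i)$. Choose $\zeta_i\in C_c^\infty(B_{4r}(z_i))$ with $\zeta_i\ge0$ and $|\nabla\zeta_i|\les1/r$, such that $\zeta:=\sum\zeta_i\le1$, and $\zeta=1$ on $U:=\bigcup_{i\le l}B_{2r}(z_i)\supset\overline Q$. Set
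\[
w:=(1-\zeta)u+\sum_i\zeta_ia_i,\qquad\tilde u:=w\chi_{\tilde\Om}.
\]
The field $w$ is smooth in $U$ and vanishes in the substrate. Since $K\setminus U\subset\tilde K$, the triple $(\tilde u,\tilde h,\tilde g)$ is a configuration. Further,
\[
e(w)=(1-\zeta)e(u)+\sum_i(a_i-u)\odot\nabla\zeta_i.
\]
On $\Om$ we estimate this by \eqref{eq:korn}. On $U$ we use $\sum\nabla\zeta_i=0$ and the bound on $a_i-a_{i+1}$ to get $|e(w)|\les\lambda$. The elastic energy thus increases by at most $C\lambda^2lr^n$, and the volume changes by at most $Clr^n$. Now \eqref{eq:heal} follows from $\Lambda$-minimality.

\emph{Step 2: The whole column.} For $i\ge0$ let $B^i:=B_r(z_{2i})$ and
\[
d_i:=\sup\{P(\Om;B^i)-P(F;B^i):\ F\supset\Om,\ F\setminus\Om\Subset B^i\}.
\]
The balls $B^i$ are disjoint, and $d_i=0$ if $B^i$ lies in the substrate. We choose a competitor in each of the remaining balls, and let $\tilde h$ be the rearrangement of their union from Lemma \ref{lem:miranda}. The added material moves downwards, but stays in $\{y_n\ge0\}$. Hence Step 1 applies with $l:=\lfloor L/r\rfloor+1$, and for this choice $\tilde K\cap Z=\emptyset$. We obtain
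\begin{equation}\label{eq:total}
\sum_{i\ge0}d_i+\Hn(K\cap Z)\les\Theta L.
\end{equation}

\emph{Step 3: Comparison with a translate.} Let $k\ge1$ be an integer. By \eqref{eq:total} there is $i\in\{1,\dots,k\}$ with $d_i\les\Theta L/k$. The translate $\Om':=\Om+2ire_n$ contains $\Om$, and in $B$ it is a copy of $\Om\cap B^i$. Let $F\supset\Om$ with $F\setminus\Om\Subset B$. By the submodularity of the perimeter,
\begin{equation}\label{eq:submod}
P(F\cap\Om';B)\le P(F;B)+P(\Om';B)-P(F\cup\Om';B)\le P(F;B)+d_i.
\end{equation}
Let $\tilde h$ be the rearrangement of $F\cap\Om'$, so that $h\le\tilde h\le h+2r$. This time the added material cannot fall far. If $\tilde h(y')>h(y')$, then $\Om'$ meets $B$ above $y'$, and therefore
\[
h(y')>b:=x_n-(2k+1)r.
\]
Hence Step 1 applies with $l:=4k+1$, for which $x_n-lr=b-2kr$.

We have to control the cuts which are not closed. Let $N$ be the set of all $y'\in B_r'(x')$ with $\{y'\}\times(b-2kr,b)\subset K$. By \eqref{eq:total},
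\[
2kr\,\Hm(N)\le\Hn(K\cap Z)\les\Theta L.
\]
Every $y\in\tilde K\cap Z$ with $y_n\ge b$ lies above $N$. Indeed, $g(y')\le b-2kr$ by the definition of $\tilde g$, the half-line below $y$ lies in $\tilde\Om^1$, and $\tilde\Om^1=\Om^1$ below the height $b$. This applies to the points of $\tilde K\cap B$ and to those of $\tilde K\setminus K\subset\tilde\Om^1\setminus\Om^1$. Both sets have vertical sections of length at most $2r$. Consequently,
\[
\Hn(K\cap Z)-\Hn(\tilde K\cap Z)\ge\Hn(K\cap B)-4r\Hm(N)\ge\Hn(K\cap B)-C\Theta L/k.
\]
We combine this with \eqref{eq:heal}, \eqref{eq:submod} and Lemma \ref{lem:miranda}, and take the supremum over $F$. For $k:=\lceil\sqrt{L/r}\,\rceil$ we find
\[
d_0+2\Hn(K\cap B)\les\Theta\left(kr+\frac Lk\right)\les\Theta\sqrt{Lr}.
\]
Finally, for arbitrary $F$ with $F\triangle\Om\Subset B$, submodularity and \eqref{eq:inner} give
\[
P(\Om;B)-P(F;B)\le\big(P(\Om;B)-P(F\cup\Om;B)\big)+\big(P(\Om;B)-P(F\cap\Om;B)\big)\le d_0+\Lambda|B|,
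\]
which concludes the proof.
\end{proof}

\subsection{The singular set}

Fix $\theta\in(0,1/16)$ with $C_1\le\theta^{-1/8}$, and let $\eps$ be given by Lemma \ref{lem:decay}. We set
\[
\Psi^*(x,r):=\sup_{t\ge0}\Psi(x-te_n,r),\qquad M^*(x,r):=\max\Big\{\sup_{t\ge0}M(x-te_n,r),\ 1+\eps^{-2}\|E_0\|^2_\infty\Big\}.
\]
If $B_\rho(y)\subset B_r(x)$, then $\Psi^*(y,\rho)\le\Psi^*(x,r)$ and $M^*(y,\rho)\le(r/\rho)^nM^*(x,r)$. The following criterion requires no smallness of the elastic energy.

\begin{prop}\label{prop:crit}
Let $\eps_0:=8^{1-n}\eps^{2n-1}$. If $\limsup_{r\to0}r^{1-n}\Psi^*(x,r)<\eps_0$, then $x$ is regular.
\end{prop}
\begin{proof}
Call $(y,r)$ \emph{good} if $B_r(y-te_n)$ is $\eps$-flat for all $t\ge0$. In this case $M^*(y,4\theta r)\le\theta^{-1/8}M^*(y,4r)$ by Lemma \ref{lem:decay}. Hence, if $(y,r)$ is good for all $r\in[\rho,R]$, then
\begin{equation}\label{eq:growth}
M^*(y,4r)\le\theta^{-n}(R/r)^{1/8}M^*(y,4R)\qquad\text{for }r\in[\rho,R].
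\end{equation}
Below, $A$ denotes constants which may depend on the minimizer and on $x$, but not on $y$, $\rho$, $r$ or $R$.

Let $R$ be small and $y\in B_R(x)$. For $r\in[\eps R/4,R]$ we have
\[
\Psi^*(y,r/\eps)\le\Psi^*(x,2R/\eps)\le\eps_0(2R/\eps)^{n-1}\le\eps r^{n-1},
\]
so that $(y,r)$ is good. In particular, $(x,R)$ is good for all small $R$. Thus \eqref{eq:growth} at the point $x$ gives $M^*(y,4R)\le2^nM^*(x,8R)\le AR^{-1/8}$.

Suppose now that $(y,r)$ is good for all $r\in[\rho,R]$, where $\rho\le\eps R/4$. For these $r$ we have $M^*(y,4r)\le Ar^{-1/8}$ by \eqref{eq:growth}. Proposition \ref{prop:column}, applied to the balls $B_{r/4}(y-te_n)$, yields
\begin{equation}\label{eq:almost}
\Psi^*(y,r/4)\le Ar^{n-1+3/8}.
\end{equation}
We fix $R$ so small that $AR^{3/8}\le\eps(\eps/4)^{n-1}$. Then \eqref{eq:almost} shows that $(y,\eps r/4)$ is good, and we may replace $\rho$ by $\eps\rho/4$. By induction, \eqref{eq:almost} holds for all $y\in B_R(x)$ and all $r\le R$.

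The rectifiable set $K$ therefore has density zero at every point of $B_R(x)$, and is negligible there. The regularity of $\Om$ follows from Theorem \ref{th:minsurf}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
(i) The points which are not regular form a relatively closed subset of $\omega\times[0,\infty)$. Since $h$ is locally bounded, its projection $S$ is relatively closed in $\omega$. By Propositions \ref{prop:dev} and \ref{prop:crit},
\[
\limsup_{r\to0}\frac{m(B'_r(x'))}{r^{n-2}}\ge\frac{\eps_0}2\qquad\text{for every }x'\in S.
\]
Hence $\Hm\res S\le Cm$ (see \cite[Theorem 2.56]{AFP}), and we conclude by \eqref{eq:mass}.

(ii) For $\Hn$-a.e.\ $x\notin\Gamma$ we have $x\in\Om^0\cup\Om^1$ and $\mu(B_r(x))=o(r^{n-1})$. We show that such a point is not in $\supp\mu$. For $x\in\Om^0$ this follows from \eqref{eq:dens}.

Let $x\in\Om^1$. We choose $\rho\in(r,2r)$ such that $A:=B_\rho(x)\setminus\Om$ satisfies $P(A)=o(r^{n-1})$. Let $t\ge0$ and $y\in\Gamma\cap B_r(x-te_n)$. If $y+te_n\in\Om^1$, then $y\in K$ and $y+te_n\in K$. Otherwise $y+te_n\in A^1\cup\partial^*A$, up to a negligible set. Testing \eqref{eq:calib} with mollifications of $\chi_{A-te_n}$, we get $\frac12\mu((A^1\cup\partial^*A)-te_n)\le P(A)+\Lambda|A|$. Thus, uniformly in $t$,
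\[
\Psi(x-te_n,r)\le\mu(B_r(x-te_n))\le\mu(B_r(x))+2P(A)+2\Lambda|A|=o(r^{n-1}).
\]
By Proposition \ref{prop:crit}, all points $x-te_n$ are regular. Since they belong to $\Om^1$, none of them is in $\supp\mu$.

We have shown that $\Hn(\supp\mu\setminus\Gamma)=0$, and that the open set $O:=\Om^1\setminus\supp\mu$ contains the half-line below each of its points. Hence $O$ is the subgraph of a lower semicontinuous representative of $h$, and $\partial O=\supp\mu$. As $J_u$ is negligible in $O$, we have $u\in H^1_{\rm loc}(O)$.
\end{proof}

For the volume constrained problems, we obtain \eqref{eq:intro} and the Euler--Lagrange equation in its classical form.

\begin{coroll}
Theorem \ref{th:main} applies to the minimizers of Proposition \ref{prop:penal}. Let $\omega_0$ be the set of points of $\omega\setminus S$ above which $\partial O$ has no vertical tangent plane. Then $\omega_0$ is open, $|\omega\setminus\omega_0|=0$, $h\in C^{1,\alpha}_{\rm loc}(\omega_0)$, and $\nabla h=0$ on $\omega_0\cap\{h=0\}$. On $\omega_0\cap\{0<h<\bar h\}$, with $\bar h=\infty$ in case (ii), the profile is smooth, $u$ is smooth up to the graph, and
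\begin{equation}\label{eq:ELh}
W(e(u)+E_0)(x',h(x'))-\dv\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}=\mathrm{const}.
\end{equation}
\end{coroll}
\begin{proof}
Above $\omega\setminus S$, the set $\{\nu_n=0\}\subset\partial O$ is closed, and its projection is negligible by the area formula. Elsewhere $\partial O$ is locally a $C^{1,\alpha}$ graph over $\omega$. Since $h\ge0$, this gives the first assertions. Where $0<h<\bar h$, the Schauder estimates for the traction problem show that $u$ is $C^{1,\alpha}$ up to the graph. We can therefore extend $u$ across the graph as a $C^1$ field and perform volume preserving variations of $h$. This gives \eqref{eq:ELh} in the weak sense. Smoothness follows by applying Schauder estimates alternately to $h$ and $u$, as in \cite{FFLM}.
\end{proof}

\section{A minimizer with a cut}\label{sec:crack}

If $\Hn(K)>0$, then every set $S$ as in Theorem \ref{th:main} satisfies $\Hm(S)>0$. The following result therefore shows that the dimension in that theorem is optimal.

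\begin{theorem}\label{th:crack}
For every $n\ge2$ there are a positive definite $W$, a bounded Lipschitz field $E_0$, and a $2$-minimizer on $\omega=(-1,1)^{n-1}$ with $\Hn(K)>0$. For $n=2$, it minimizes the energy among all configurations of the same volume which agree with it near $\partial\omega\times\R$.
\end{theorem}

The example is built on the classical opening mode field at a crack tip (see \cite{Wil}), and we prove minimality by duality. The corresponding question for the Mumford--Shah functional was settled in \cite{BD} by other methods.

For a function $f$ on $\R^2$, let $\sigma(f):=\operatorname{cof}D^2f$, which is symmetric and divergence free. We write $\|f\|_A^2:=\int_A|D^2f|^2$, omit $A$ if $A=\R^2$, and denote the corresponding bilinear form by $\langle\cdot,\cdot\rangle$. The Airy function of the crack tip is
\[
\Phi(z):=\frac1{3\sqrt\pi}(|z|-z_2)^{3/2}.
\]
It is convex, it is of class $C^{2,1}$ away from the origin, and it vanishes like $|z_1|^3$ on the slit $\{0\}\times(0,\infty)$. Off the slit, $\sigma(\Phi)=e(U)$ for a $\frac12$-homogeneous field $U$, whose jump is $U(0^+,y)-U(0^-,y)=c_1\sqrt y\,e_1$ with $c_1=4\sqrt{2/\pi}$. We set
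\[
\Phi_p:=\Phi(\cdot-p),\qquad\ell(f):=c_1\int_0^\infty\partial_{22}f(0,y)\sqrt y\ud y.
\]

\begin{lemma}\label{lem:release}
Let $p\in\R^2$, $\vartheta\in C_c^\infty(\R^2)$ and $\phi:=\vartheta\Phi_p$. Then
\[
2\ell(\Phi_p-\phi)-\|\Phi_p-\phi-\Phi\|^2=2p_2-\|\phi\|^2.
\]
\end{lemma}
\begin{proof}
We integrate by parts against $U$, $U(\cdot-p)$ and their difference. The fluxes through small circles around the tips and through large circles tend to zero by homogeneity, so that only the slits contribute. Since $D^2\Phi_p$ and $D^2\phi$ vanish on the translated slit, we get
\[
\langle\phi,\Phi\rangle=-\ell(\phi),\qquad\langle\phi,\Phi_p\rangle=0,\qquad\|\Phi_p-\Phi\|^2=\ell(\Phi_p)+\ell(\Phi_{-p}).
\]
The left-hand side in the lemma is therefore $\ell(\Phi_p)-\ell(\Phi_{-p})-\|\phi\|^2$. An integration by parts and the substitution $s=|(0,y)-p|-(y-p_2)$ give
\[
\ell(\Phi_p)=\frac2\pi\int_0^{p_2+|p|}\frac{s\ud s}{\sqrt{|p|^2-(s-p_2)^2}}.
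\]
Hence $\ell(\Phi_p)-\ell(\Phi_{-p})$ is the same expression with lower limit $p_2-|p|$, which equals $2p_2$.
\end{proof}

\begin{lemma}\label{lem:cutoff}
Let $w:[0,\infty)\to(0,\infty)$ be non-decreasing. There is $\vartheta\in C_c^\infty(B_8;[0,1])$, equal to one near $\{z\in B_4:\ z_2\ge0,\ |z_1|\le w(z_2)\}$, such that $\|\vartheta\Phi\|^2\le C\int_0^\infty\min\{1,w(t)/t\}^2\ud t$ with an absolute constant $C$.
\end{lemma}
\begin{proof}
Let $(\zeta_k)_{k\in\mathbb Z}$ be a dyadic partition of unity with $\supp\zeta_k\subset\{2^{k-1}<|z|<2^{k+1}\}$, and set $w_k:=2w(2^{k+1})$. Fix $\beta\in C_c^\infty((-2,2);[0,1])$ with $\beta=1$ on $[-1,1]$. Let $\vartheta_k:=\zeta_k$ if $w_k\ge2^{k-3}$, and $\vartheta_k:=\zeta_k\,\beta(z_1/w_k)\chi_{\{z_2>0\}}$ otherwise. Then $\vartheta:=\sum_{k\le2}\vartheta_k$ is equal to one where required.

In the first case, $\|\vartheta_k\Phi\|^2\le C2^k$. In the second case, $\supp\vartheta_k$ has area at most $C2^kw_k$, and $|D^j\Phi|\le C2^{-3k/2}w_k^{3-j}$ on it for $j\le2$. Thus $\|\vartheta_k\Phi\|^2\le C2^k(2^{-k}w_k)^3$. We sum over $k$, using the bounded overlap of the supports and the monotonicity of $w$.
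\end{proof}

\begin{proof}[Proof of Theorem \ref{th:crack}]
\emph{Step 1: The configuration.} Let first $n=2$. We use coordinates $(x,y)$ in which the substrate is $\{y<-3\}$, and set
\[
h(x):=3+\sqrt{2|x|-x^2},\qquad g(0):=0,\qquad g:=\infty\ \text{ elsewhere}.
\]
The free surface consists of two quarter circles and a cut, and has energy $\pi+6$.

For small $\delta>0$ let $T:=\operatorname{diag}(\delta,1)$ and $W(E):=\delta|T^{-1}ET^{-1}|^2$. We write the elastic quantities in the variables $z=(\delta x,y)$, replacing $u$ by $T^{-1}u$ and $E_0$ by $T^{-1}E_0T^{-1}$. The elastic energy then becomes $\int|e(u)+E_0|^2\ud z$, taken over the film in the strip $Z:=(-\delta,\delta)\times\R$. All constants below are independent of $\delta$.

Let $\chi,\chi_0$ be smooth functions of $y$ with values in $[0,1]$, such that $\chi=1$ on $[-1,1]$, $\supp\chi\subset(-2,2)$, $\chi_0=1$ for $y\ge-2$, and $\chi_0=0$ for $y\le-3$. We set
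\[
u:=\chi_0U\ \text{ in the film},\qquad E_0:=\sigma(\chi\Phi)-e(\chi_0U).
\]
Then $E_0$ is bounded and Lipschitz in $Z$, and vanishes for $|y|\le1$. The elastic energy is $\mathcal E:=\|\chi\Phi\|_Z^2$, which tends to zero with $\delta$.

Both assertions follow if no competitor, with elastic energy $\tilde{\mathcal E}$ and surface energy $\tilde{\mathcal S}$, satisfies
\begin{equation}\label{eq:better}
\tilde{\mathcal E}+\tilde{\mathcal S}+2\Big(\int_{-1}^1(h-\tilde h)\ud x\Big)_+<\mathcal E+\pi+6.
\end{equation}
Assume that there is one. As in \cite{BC,FFLM}, we describe its shape by the lower semicontinuous profile $\min\{\tilde h(x^-),\tilde h(x^+),\tilde g(x)\}$. Its completed graph $\gamma$ is a curve of length $\tilde{\mathcal S}$, which runs from left to right and traverses each cut twice. Below $\gamma$ we have $\tilde u\in H^1_{\rm loc}$.

\emph{Step 2: The surface energy.} Let $(x_0,y_0)$ be a lowest point of $\gamma$, and $p:=(\delta x_0,y_0)$. For a.e.\ $0<y<\min\{y_0,1\}$ we have
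\[
\int_{-\delta}^\delta e_{11}(\tilde u)\ud z_1=U_1(\delta,y)-U_1(-\delta,y)\ge c_1\sqrt y,
\]
because $e_{11}(U)=\partial_{22}\Phi\ge0$. By H\"older's inequality and \eqref{eq:better}, this forces $y_0\le C\sqrt\delta$.

We split the part of the film above the height $3$ along $\{x=x_0\}$, and translate the left piece by $2$ to the right. The resulting set has area $a\ge\pi/2-\int(h-\tilde h)$. By the isoperimetric inequality in a half-plane, $\gamma$ has length at least $\sqrt{2\pi a}\ge\min\{\pi,2a\}$ in $\{y>3\}$. We write its length in $\{y<3\}$ as $2(3-y_0)+X$, where $X\ge0$. Then \eqref{eq:better} implies
\begin{equation}\label{eq:better2}
\tilde{\mathcal E}-\mathcal E<2y_0-X.
\end{equation}
In particular, $X$ and $|p|$ tend to zero with $\delta$.

For $0\le t\le5/2-y_0$, let $x_0-w_-(t)$ and $x_0+w_+(t)$ be the abscissae of the first and the last point of $\gamma$ at height $y_0+t$. We extend the non-decreasing functions $w_\pm$ by zero to the left and by constants to the right. Since $X<1$, the curve stays in $\{y<3\}$ between these points. The graphs of $w_\pm$ are inscribed in $\gamma$, and so
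\[
\sum_\pm\left(\int\Big(\sqrt{1+w_\pm'^2}-1\Big)\ud t+|D^sw_\pm|(\R)\right)\le X.
\]
Separating the slopes below and above one, we can write $w_++w_-=w_1+w_2$ with $w_1(0)=0$, $\int w_1'^2\le CX$ and $0\le w_2\le CX$. Let $\eta>0$ and $w:=\delta(w_++w_-)+\eta$. Hardy's inequality for $w_1$ gives
\begin{equation}\label{eq:hardy}
\int_0^\infty\min\{1,w(t)/t\}^2\ud t\le C(\delta X+\eta).
\end{equation}

\emph{Step 3: The elastic energy.} With $\vartheta$ from Lemma \ref{lem:cutoff}, set $\phi:=(\vartheta\Phi)(\cdot-p)$, $\Phi^*:=\Phi_p-\phi\ge0$ and $\Xi:=\Phi^*-\Phi$. The field $\tau:=\sigma(\chi\Phi^*)$ is smooth and divergence free in $\overline Z$. It vanishes near $\gamma$, above $\gamma$, and near the substrate. Since $\tilde u=u$ near $\partial Z$, we have $\int_Z\tau:(e(\tilde u)-e(u))=\ell(\chi\Phi^*)$. Therefore
\[
\tilde{\mathcal E}\ge\int_Z\big(2\tau:(e(\tilde u)+E_0)-|\tau|^2\big)\ud z=\mathcal E-\|\chi\Xi\|_Z^2+2\ell(\chi\Phi^*).
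\]

We now remove the cut-off $\chi$. Two integrations by parts show that
\[
\ell((1-\chi)\Phi^*)=-\frac{c_1}4\int_1^\infty(1-\chi)\Phi^*(0,y)\,y^{-3/2}\ud y\le0.
\]
For $1\le|y|\le2$, the function $\Phi_p-\Phi$ and its first two derivatives are bounded by $C|p|$ in $Z$. Using also Poincar\'e's inequality for $\phi$, we get
\[
\|\chi\Xi\|_Z^2\le\|\Xi\|^2_{Z\cap\{|y|<1\}}+C\delta|p|^2+C\|\phi\|^2.
\]
On the unit disc $B$ around $(0,-11)$ we have $\Xi=\Phi_p-\Phi$. The fields $\partial_1D^2\Phi$ and $\partial_2D^2\Phi$ are linearly independent there, so that $\|\Xi\|_B^2\ge|p|^2/C$. For small $\delta$ we conclude that $\|\chi\Xi\|_Z^2\le\|\Xi\|^2+C\|\phi\|^2$. Lemmas \ref{lem:release} and \ref{lem:cutoff} and \eqref{eq:hardy} now give
\[
\tilde{\mathcal E}-\mathcal E\ge2y_0-C\|\phi\|^2\ge2y_0-C(\delta X+\eta).
\]
If $C\delta\le1$, this contradicts \eqref{eq:better2} as $\eta\to0$.

\emph{Step 4: Higher dimensions.} For $n\ge3$ we place the planar example in the $(x_1,x_n)$-plane and extend it constantly in the other variables. We take $W(E):=W_2(\bar E)+|E-\bar E|^2$, where $W_2$ is the planar energy density and $\bar E$ is the $(1,n)$-block of $E$. By the slicing properties of $BV$ and $GSBD$ functions (see \cite{AFP,DM}), a competitor induces a planar competitor on almost every parallel plane. By Fubini's theorem and the coarea inequality, its energy is at least the integral of the planar energies, with equality for the extended example. Integrating the planar inequality finishes the proof.
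\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AFP} L.~Ambrosio, N.~Fusco, D.~Pallara. \emph{Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.
\bibitem{BGZ} P.~Bella, M.~Goldman, B.~Zwicknagl. Study of island formation in epitaxially strained films on unbounded domains. \emph{Arch. Ration. Mech. Anal.} 218 (2015), 163--217.
\bibitem{Bon} M.~Bonacini. Stability of equilibrium configurations for elastic films in two and three dimensions. \emph{Adv. Calc. Var.} 8 (2015), 117--153.
\bibitem{BD} A.~Bonnet, G.~David. Cracktip is a global Mumford--Shah minimizer. \emph{Ast\'erisque} 274 (2001).
\bibitem{BC} E.~Bonnetier, A.~Chambolle. Computing the equilibrium configuration of epitaxially strained crystalline films. \emph{SIAM J. Appl. Math.} 62 (2002), 1093--1121.
\bibitem{BCS} A.~Braides, A.~Chambolle, M.~Solci. A relaxation result for energies defined on pairs set-function and applications. \emph{ESAIM Control Optim. Calc. Var.} 13 (2007), 717--734.
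\bibitem{CCS} F.~Cagnetti, A.~Chambolle, L.~Scardia. Korn and Poincar\'e--Korn inequalities for functions with a small jump set. \emph{Math. Ann.} 383 (2022), 1179--1216.
\bibitem{CC} A.~Chambolle, V.~Crismale. Equilibrium configurations for nonhomogeneous linearly elastic materials with surface discontinuities. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 24 (2023); arXiv:2006.00480.
\bibitem{CL} A.~Chambolle, C.~J.~Larsen. $C^\infty$ regularity of the free boundary for a two-dimensional optimal compliance problem. \emph{Calc. Var. Partial Differential Equations} 18 (2003), 77--94.
\bibitem{CS} A.~Chambolle, M.~Solci. Interaction of a bulk and a surface energy with a geometrical constraint. \emph{SIAM J. Math. Anal.} 39 (2007), 77--102.
\bibitem{CT} G.~E.~Comi, M.~Torres. One-sided approximation of sets of finite perimeter. \emph{Rend. Lincei Mat. Appl.} 28 (2017), 181--190.
\bibitem{CF} V.~Crismale, M.~Friedrich. Equilibrium configurations for epitaxially strained films and material voids in three-dimensional linear elasticity. \emph{Arch. Ration. Mech. Anal.} 237 (2020), 1041--1098.
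\bibitem{DM} G.~Dal~Maso. Generalised functions of bounded deformation. \emph{J. Eur. Math. Soc.} 15 (2013), 1943--1997.
\bibitem{DCL} E.~De~Giorgi, M.~Carriero, A.~Leaci. Existence theorem for a minimum problem with free discontinuity set. \emph{Arch. Ration. Mech. Anal.} 108 (1989), 195--218.
\bibitem{FFLM} I.~Fonseca, N.~Fusco, G.~Leoni, M.~Morini. Equilibrium configurations of epitaxially strained crystalline films: existence and regularity results. \emph{Arch. Ration. Mech. Anal.} 186 (2007), 477--537.
\bibitem{Fri} M.~Friedrich. A piecewise Korn inequality in $SBD$ and applications to embedding and density results. \emph{SIAM J. Math. Anal.} 50 (2018), 3842--3918.
\bibitem{FJ} N.~Fusco, V.~Julin. On the regularity of critical and minimal sets of a free interface problem. \emph{Interfaces Free Bound.} 17 (2015), 117--142.
\bibitem{FM} N.~Fusco, M.~Morini. Equilibrium configurations of epitaxially strained elastic films: second order minimality conditions and qualitative properties of solutions. \emph{Arch. Ration. Mech. Anal.} 203 (2012), 247--327.
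\bibitem{GN} H.~Gao, W.~D.~Nix. Surface roughening of heteroepitaxial thin films. \emph{Annu. Rev. Mater. Sci.} 29 (1999), 173--209.
\bibitem{Giu} E.~Giusti. \emph{Minimal surfaces and functions of bounded variation}. Birkh\"auser, 1984.
\bibitem{HK} P.~Haj{\l}asz, P.~Koskela. Sobolev met Poincar\'e. \emph{Mem. Amer. Math. Soc.} 145 (2000), no.~688.
\bibitem{KP} S.~Kholmatov, P.~Piovano. Existence of minimizers for the SDRI model in $\R^n$: wetting and dewetting regimes with mismatch strain. arXiv:2305.10304.
\bibitem{LLL} C.~Labourie, L.~Lamberti, A.~Lemenant. Good access to the crack and integrability of the full gradient for Griffith almost-minimizers in the plane. arXiv:2607.19229.
\bibitem{Lin} F.-H.~Lin. Variational problems with free interfaces. \emph{Calc. Var. Partial Differential Equations} 1 (1993), 149--168.
\bibitem{Mag} F.~Maggi. \emph{Sets of finite perimeter and geometric variational problems}. Cambridge University Press, 2012.
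\bibitem{SM} B.~J.~Spencer, D.~I.~Meiron. Nonlinear evolution of the stress-driven morphological instability in a two-dimensional semi-infinite solid. \emph{Acta Metall. Mater.} 42 (1994), 3629--3641.
\bibitem{Tam} I.~Tamanini. Boundaries of Caccioppoli sets with H\"older-continuous normal vector. \emph{J. Reine Angew. Math.} 334 (1982), 27--39.
\bibitem{Wil} M.~L.~Williams. On the stress distribution at the base of a stationary crack. \emph{J. Appl. Mech.} 24 (1957), 109--114.
\end{thebibliography}

\end{document}
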